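\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\C}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\Err}{\mathcal E_N}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
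\DeclareMathOperator{\mmse}{mmse}

\title{Bayes-optimal M-estimation\\ in high-dimensional linear regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider linear regression with Gaussian covariates when the number of samples is proportional to the dimension $N$. In this regime convex M-estimators generally fall short of the Bayes risk. We prove that the gap closes once convexity is dropped. For any prior on $\R^N$ with a fourth-moment bound and any smooth noise density of finite variance, and away from phase transitions, every global minimizer of an explicit penalized loss lies within $o(\sqrt N)$ of the posterior mean. The loss and the penalty are those proposed for log-concave models by Bean, Bickel, El Karoui and Yu and by Advani and Ganguli. For a product prior both are separable. The result is stable under mismatch in the prior and in the noise. It also yields one optimization procedure that approaches the Bayes estimator for all stationary signals and all such noise densities, without knowing either. This answers, for the linear model, a question of Barbier, Chen, Panchenko and S\'aenz on the generality of the equivalence between sampling and optimizing.
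\end{abstract}

\section{Introduction and set-up}

In high-dimensional regression an estimator is usually obtained either by averaging over a posterior distribution or by minimizing a penalized empirical loss, which is called M-estimation. Barbier, Chen, Panchenko and S\'aenz \cite{BCPS} computed the error of a mismatched posterior mean with Gaussian prior and log-concave likelihood. They noted that for the quadratic loss this error equals that of ridge regression, and they asked how general such an equivalence between sampling and optimizing is.

The mode of the true posterior is in general suboptimal, even under log-concavity \cite{BBEY,AG1}. The question is therefore whether \emph{some} loss and penalty, built from the laws of the noise and of the signal, reproduce the posterior mean. For log-concave models candidates were identified in \cite{BBEY,AG1,AG2}. Beyond that class convex procedures face a provable barrier \cite{CM}. The candidates then become non-convex, and their global minimizer could be unrelated to the posterior. We prove that it is nevertheless the posterior mean.

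\subsection{Our model}

The coefficients $x^*\in\R^N$ have an arbitrary law $P_*$, depending on $N$, with
\begin{equation}\label{moment}
\E\|x^*\|^4\le K_0N^2 .
\end{equation}
Fix $\alpha>0$ and put $M=\lfloor\alpha N\rfloor$. Let $G$ be an $M\times N$ matrix of independent standard Gaussian entries and let $\bar G=G/\sqrt N$. The data are $\D=(G,y)$, where
\[
y=\bar Gx^*+z .
\]
The $z_k$ are i.i.d.\ with a fixed density $p_*$, and $x^*,G,z$ are independent. The Bayes estimator, its loss and its risk are
\[
\hat x=\E[x^*\mid\D],\qquad \Err=\frac1N\|\hat x-x^*\|^2,\qquad \mmse_N(\alpha)=\E\,\Err .
\]
Covariates with a known covariance $\Gamma$ are covered by replacing $x^*$ with $\Gamma^{1/2}x^*$. We call $\alpha$ \emph{regular} if the Bayes risk does not jump there:
\begin{equation}\label{regular}
\lim_{\beta\downarrow0}\limsup_{N\to\infty}\big(\mmse_N(\alpha-\beta)-\mmse_N(\alpha+\beta)\big)=0 .
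\end{equation}
The functions $\mmse_N$ are bounded and non-increasing. Along any subsequence on which they converge, all but countably many $\alpha$ are therefore regular.

The statistician postulates a prior $P$ on $\R^N$ and a noise density $p$, which may both be wrong, and chooses a number $v>0$. Throughout, a numerical subscript on a density denotes Gaussian smoothing, so that $p_v=p*\mathcal N(0,v)$. Let $J_v=\int (p_v')^2/p_v$ be the Fisher information of $p_v$ and let $\gamma=MJ_v/N$. Define a loss and a penalty by
\begin{align}
\ell_v(s)&=\sup_{w\in\R}\Big\{-\ln p_v(w)-\frac{(w-s)^2}{2v}\Big\},\label{loss}\\
R_\gamma(m)&=\sup_{w\in\R^N}\Big\{-\ln\int e^{-\gamma\|w-x\|^2/2}P(dx)-\frac\gamma2\|w-m\|^2\Big\}.\label{penalty}
\end{align}
Their proximal maps are the posterior means for denoising $p$ and $P$ in Gaussian noise of variance $v$ and $1/\gamma$. If $P$ is a product measure, then $R_\gamma$ is a sum over coordinates. We study the global minimizers over $m\in\R^N$ of
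\begin{equation}\label{cost}
\C(m)=\sum_{k\le M}\ell_v\big(y_k-(\bar Gm)_k\big)+R_\gamma(m)-\frac{MJ_vv}2 .
\end{equation}
The last term matters only when different triples $(P,p,v)$ are compared.

\subsection{Main results and contributions}

Suppose that $\alpha$ is regular, that $(P,p)=(P_*,p_*)$, and that $v$ is the posterior variance per coordinate. Theorem~\ref{thm:main} states that every global minimizer $\tilde x$ of $\C$ satisfies
\[
\frac1N\|\tilde x-\hat x\|^2\longrightarrow0\quad\text{in probability}.
\]
Neither log-concavity nor independence of the coordinates of $x^*$ is assumed. The theorem also shows that the left side stays small when $P$, $p$ and $v$ are slightly misspecified.

We draw two consequences. For i.i.d.\ coefficients, an M-estimator with a deterministic separable loss and penalty attains the Bayes risk (Theorem~\ref{thm:iid}). This includes the phases in which approximate message passing is suboptimal, and it shows that the barrier of \cite{CM} is caused by convexity alone. Next, consider the situation that motivates \cite{BCPS}, in which the laws of the coefficients and of the noise are both unknown. Minimizing \eqref{cost} also over a fixed list of models, with a small ridge term, approaches the true Bayes estimator for every stationary signal (Theorem~\ref{thm:univ}).

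The proof does not use a replica formula. Its starting point is that $\exp(-\min\C)$, as a function of $y$, has expected integral at most $CN$. It therefore cannot be much larger than the true density of $y$, whatever that density is. The bound follows from a Gaussian comparison for the Wills functional and from a one-dimensional concavity property of the loss \eqref{loss}, which replaces log-concavity (Lemma~\ref{lem:1d}). A version of the bound that leaves out a block of samples shows that $-\C(m)$ is smaller by an amount of order $N$ unless $m$ is close to $\hat x$. An argument with many replicas shows that the bound is attained near $\hat x$.

These are statistical results. We do not claim that $\C$ can always be minimized efficiently, and we do not treat generalized linear models.

\subsection{Related works}

The loss \eqref{loss} is due to Bean, Bickel, El Karoui and Yu \cite{BBEY}, for log-concave noise and no penalty. The penalty \eqref{penalty} is Gribonval's \cite{Gri}. It is also the implicit regularizer of plug-and-play methods with a Bayes denoiser \cite{Xu}. Advani and Ganguli \cite{AG1,AG2} combined the two and predicted Bayes optimality in log-concave models by replica and message-passing arguments. For rigorous results in convex settings see \cite{CM,AKLZ,TPT}. The Bayes risk for i.i.d.\ priors was determined in \cite{BKMMZ}.

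Non-convex M-estimators have been analyzed in \cite{Vil,MS,LAP}. Free energies of perceptron models have recently been computed without concavity \cite{OAI,ChM}, and the Shcherbina--Tirozzi model behind \cite{BCPS} has been revisited in \cite{CCM}. To our knowledge these works do not decide whether a non-convex M-estimator attains the Bayes risk in general. For Gaussian noise and a product prior, \eqref{cost} is the Thouless--Anderson--Palmer free energy with its Onsager term linearized. Celentano, Fan, Lin and Mei \cite{CFLM} proved that this free energy has a local minimizer near the posterior mean. Estimation of an unknown i.i.d.\ prior under Gaussian noise is studied in \cite{MSS,FGSW}, and universal almost lossless recovery of stationary signals in \cite{JP}.

Several of our tools are borrowed. Lemma~\ref{lem:comp} is a form of Gordon's inequality \cite{Gor} with an exponential in the manner of Stojnic \cite{Sto}. The Gaussian representation of the Wills functional is Vitale's \cite{Vit}, and its link with maximized likelihoods is developed in \cite{Mou}. Passing from an integral bound to a Hellinger bound follows Barron and Cover \cite{BC}. The many-replica argument adapts an idea of Subag \cite{Sub} and of Chen, Panchenko and Subag \cite{CPS}.

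\subsection{Organization}

Section~\ref{sec:wills} relates the problem to the Wills functional, and Section~\ref{sec:results} states the results. Section~\ref{sec:conc} contains concentration estimates for the true posterior. Sections~\ref{sec:upper} and~\ref{sec:lower} prove the upper and the lower bound on $-\C$. Section~\ref{sec:proofmain} proves Theorem~\ref{thm:main}, and Section~\ref{sec:others} proves the remaining statements.

\section{Connection to the Wills functional}\label{sec:wills}

From now on we write $H=-\C$. The letters $\xi$ and $g$ denote standard Gaussian variables or vectors, independent of everything else. The true conditional density of $y$ given $G$ is
\[
Z_*=\int\prod_{k\le M}p_*\big(y_k-(\bar Gx)_k\big)P_*(dx).
\]
It is positive under our assumptions, so every function $X\ge0$ of the data satisfies
\begin{equation}\label{change}
\E\frac{X(G,y)}{Z_*}=\E_G\int_{\R^M}X(G,y)\,dy .
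\end{equation}
On the right side the signal has disappeared and $G$ is independent of $y$.

For $F:\R^N\to[-\infty,\infty)$ and $r\ge0$, define the Wills functional
\[
W_r(F)=\E\exp\sup_m\Big\{F(m)+\sqrt r\,g\cdot m-\frac r2\|m\|^2\Big\}.
\]
For $r>0$ the substitution $g=\sqrt r\,w$ gives
\[
W_r(F)=\Big(\frac r{2\pi}\Big)^{N/2}\int\exp\sup_m\Big\{F(m)-\frac r2\|w-m\|^2\Big\}\,dw .
\]
Hence $W_r$ is invariant under translations of $F$. By \eqref{penalty}, for $F=-R_\gamma$ and $r=\gamma$ the integrand is at most $\int e^{-\gamma\|w-x\|^2/2}P(dx)$. Thus, for every prior $P$,
\begin{equation}\label{willsprior}
W_\gamma(-R_\gamma)\le1 .
\end{equation}
The next two lemmas show how adding samples acts on $W_r$.

\begin{lemma}\label{lem:comp}
Let $(F_i,m_i)_{i\in I}$ be a family in $\R\times\R^D$ with $\|m_i\|^2=b$ for all $i$. Let $G$ be an $n\times D$ standard Gaussian matrix and let $f:\R^n\to\R$ be $\tau$-Lipschitz. Then
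\[
\E\exp\sup_i\{F_i+f(Gm_i)\}\le\E e^{f(\sqrt b\,\xi)}\;\E\exp\sup_i\Big\{F_i+\tau g\cdot m_i-\frac{\tau^2}2\|m_i\|^2\Big\}.
\]
\end{lemma}

\begin{proof}
By separability, monotone convergence and mollification, we may assume that $I$ is finite and that $f$ is smooth with bounded derivatives. With one more standard Gaussian variable $g_0$, put
\[
X_i=\sqrt t\,Gm_i+\sqrt{(1-t)b}\,\xi,\qquad Y_i=\sqrt{tb}\,g_0+\sqrt{1-t}\,g\cdot m_i,\qquad t\in[0,1].
\]
The $t$-derivatives of $\E X_iX_j^\top$ and $\E Y_iY_j$ are $-(b-m_i\cdot m_j)I_n$ and $b-m_i\cdot m_j$. Both vanish for $i=j$. For $a\ge1$ let $\Phi(x)=(\sum_ie^{ax_i})^{1/a}$, so that $\partial_{ij}\Phi\le0$ for $i\ne j$. Gaussian integration by parts gives
\[
\frac d{dt}\E\Phi\big((F_i+f(X_i)+\tau Y_i)_i\big)
=\frac12\sum_{i\ne j}(b-m_i\cdot m_j)\,\E\big[\partial_{ij}\Phi\,\big(\tau^2-\nabla f(X_i)\cdot\nabla f(X_j)\big)\big]\le0 .
\]
Compare $t=1$ with $t=0$, let $a\to\infty$, and divide by $\E e^{\tau\sqrt b\,g_0}=e^{\tau^2b/2}$.
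\end{proof}

\begin{lemma}\label{lem:int}
Let $G$ be an $n\times N$ standard Gaussian matrix, $\bar G=G/\sqrt N$, and let $f:\R^n\to\R$ be $\tau$-Lipschitz with $\int e^f<\infty$. For every $F$ and $r\ge0$,
\[
\E\int_{\R^n}W_r\big(F+f(y-\bar G\,\cdot\,)\big)\,dy\le W_{r+\tau^2/N}(F)\int e^f .
\]
\end{lemma}

\begin{proof}
Take first $r=0$. We may assume that $F$ is finite only on a finite set. For large $b$, lift each point $m$ of this set to $(m/\sqrt N,(b-\|m\|^2/N)^{1/2})\in\R^{N+1}$. Apply Lemma~\ref{lem:comp} to $f(y-\cdot)$ and integrate over $y$. Neither side changes if we subtract $\sqrt b$ from the last coordinate of all the lifted points: on the left this is a shift of $y$, and on the right it is translation invariance. After the subtraction the last coordinates tend to $0$ as $b\to\infty$. Fatou's lemma on the left and dominated convergence on the right give the claim. For $r>0$, apply this case to $F(m)+\sqrt r\,g\cdot m-r\|m\|^2/2$ and average over $g$.
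\end{proof}

In Lemma~\ref{lem:env} we bound $\sum_k(J_vv/2-\ell_v(w_k))$ by a $\sqrt{MJ_v}$-Lipschitz function $f$ with $\int e^f\le CN$. Since $\gamma=MJ_v/N$, Lemma~\ref{lem:int}, \eqref{change} and \eqref{willsprior} then give, for every deterministic triple $(P,p,v)$,
\begin{equation}\label{kraft}
\E\exp\big(\max_mH(m)-\ln Z_*\big)\le CN .
\end{equation}
This explains the choice of $\gamma$ and of the constant in \eqref{cost}.

\section{Main results}\label{sec:results}

Call a probability density $p=e^u$ on $\R$ \emph{$d$-smooth} if $u\in C^2$ and
\[
\max\big(|u(0)|,|u'(0)|,\|u''\|_\infty\big)\le d .
\]

\begin{assumption}\label{ass}
The true prior satisfies \eqref{moment}. The true noise density has finite variance. The true and the postulated noise densities are $d$-smooth for some finite $d$.
\end{assumption}

\begin{remark}
The function $u$ need not be concave. Finite Gaussian mixtures and Student densities of finite variance are allowed. The function $\C$ is lower semicontinuous and not identically $+\infty$. Taking $w=s$ in \eqref{loss} and $w=m$ in \eqref{penalty} shows that it tends to infinity with $\|m\|$. Hence minimizers exist.
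\end{remark}

We measure the mismatch by
\[
\mathsf d_N=\frac1N\inf_{P'}\big\{\mathsf W_2(P_*,P')^2+\KL(P'\|P)\big\}+\KL(p_*\|p),
\]
where $\mathsf W_2$ is the Wasserstein distance and $\KL$ is relative entropy. This can be small even when $P$ and $P_*$ are mutually singular.

A \emph{tuning} is a function $v=v(\D)$ with values in a deterministic subset of $[1/N,N]$ having at most $N^2$ points. Constants are allowed. We put
\[
\eps_N=\mathsf d_N+\E|v-\Err| .
\]
At a regular $\alpha$, Lemma~\ref{lem:reg} shows that $\E|v-\Err|\to0$ when $v$ is the posterior variance $\E[\Err\mid\D]$ rounded to the grid $\mathcal V_N=\{i/N:1\le i\le N^2\}$.

\begin{theorem}[Optimizing reproduces the posterior mean]\label{thm:main}
Fix a true model satisfying Assumption~\ref{ass}, a regular $\alpha$, and $d<\infty$. For every $\delta>0$ there is $\eps>0$ with the following property. For any sequence of priors $P$, $d$-smooth densities $p$ and tunings $v$ with $\limsup_N\eps_N\le\eps$,
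\[
\limsup_{N\to\infty}\Pp\Big(\exists\,m\in\R^N:\ \C(m)\le\min\C+\eps N,\ \ \|m-\hat x\|^2>\delta N\Big)\le\delta .
\]
In particular, if $\eps_N\to0$, then all global minimizers $\tilde x$ of $\C$ satisfy $\|\tilde x-\hat x\|^2/N\to0$ in probability.
\end{theorem}

For i.i.d.\ coefficients the tuning can be made deterministic and explicit. We write $h$ for differential entropy and $I$ for mutual information.

\begin{theorem}[A separable M-estimator attains the Bayes risk]\label{thm:iid}
Let $P_*=P_0^{\otimes N}$, where $X\sim P_0$ is not constant and has all moments. Let $p_*$ satisfy Assumption~\ref{ass}, have a third moment, and be the convolution of some law with a non-degenerate Gaussian. For all $\alpha$ outside a countable set, the function
\begin{equation}\label{potential}
v\mapsto\alpha\,h(z_1+\sqrt v\,\xi)+\sup_{r\ge0}\Big\{I(X;\sqrt rX+\xi)-\frac{rv}2\Big\}
\end{equation}
has a unique minimizer $v_*>0$ on $[0,\E X^2]$, and $\mmse_N(\alpha)\to v_*$. For these $\alpha$, all global minimizers $\tilde x$ of the separable cost \eqref{cost} built from $(P_*,p_*,v_*)$ satisfy
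\[
\frac1N\|\tilde x-\hat x\|^2\to0\quad\text{and}\quad\frac1N\|\tilde x-x^*\|^2\to v_*\quad\text{in probability}.
\]
\end{theorem}

The description of $v_*$ comes from \cite{BKMMZ}. The new part is the statement about $\tilde x$.

Now suppose that nothing is known about the two laws. A \emph{block prior} is the law of the first $N$ terms of a concatenation of i.i.d.\ blocks of a fixed length, where the block law has finitely many rational atoms with rational weights. For each integer $d$, fix a countable set of $d$-smooth densities whose logarithms are dense among those of all $d$-smooth densities, for locally uniform convergence. Enumerate as $(P^j,p^j)_{j\ge1}$ all pairs made of a block prior and one of these densities. Let $\C_{j,v}$ be the cost built from $(P^j,p^j,v)$. For $\eta>0$, let $\tilde x_\eta$ be the $m$-component of any minimizer of
\[
\C_{j,v}(m)+\eta\|m\|^2\qquad\text{over } j\le N,\ v\in\mathcal V_N,\ m\in\R^N .
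\]

\begin{theorem}[Unknown prior and unknown noise]\label{thm:univ}
Let $x^*$ consist of the first $N$ terms of any stationary sequence with a finite fourth moment. Let $p_*$ satisfy Assumption~\ref{ass} and let $\alpha$ be regular. For every $\delta>0$,
\[
\lim_{\eta\downarrow0}\limsup_{N\to\infty}\Pp\big(\|\tilde x_\eta-\hat x\|^2>\delta N\big)=0 .
\]
\end{theorem}

The last statement is much easier. It shows that in the log-concave model of \cite{BCPS}, whatever the size of the mismatch, the estimator studied there is also the minimizer of \eqref{cost}.

\begin{proposition}\label{prop:bcps}
Let $\|x^*\|^2/N$ be a constant, let $p_*$ be a centered Gaussian density, and let $P=\mathcal N(0,I_N/(2\kappa))$. Let $p=e^u$ be a log-concave density such that $u$, up to an additive constant, satisfies \cite[Assumption 1]{BCPS}. Suppose that the fixed-point system of \cite[Section 3]{BCPS} has a unique solution $(q,\rho,r,\bar r)$, and take $v=\rho-q$. Then the mean of the mismatched posterior and the minimizer of $\C$ differ by $o(\sqrt N)$ in probability.
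\end{proposition}

\begin{example}[Quadratic loss]
If $p=\mathcal N(0,\Delta)$, then $\ell_v(s)=s^2/(2\Delta)$ up to a constant, and $\gamma=M/(N(\Delta+v))$. For the prior $\mathcal N(0,I_N/(2\kappa))$ the penalty is $\kappa\|m\|^2$ up to a constant, and we recover ridge regression. For the uniform prior on $\{-1,1\}^N$ the penalty is finite on $[-1,1]^N$, where
\[
R_\gamma(m)=\sum_{i\le N}\Big(\frac{1+m_i}2\ln(1+m_i)+\frac{1-m_i}2\ln(1-m_i)+\frac\gamma2(1-m_i^2)\Big).
\]
It is non-convex when $\gamma>1$. By Theorem~\ref{thm:iid}, least squares with this penalty and $v=v_*$ is asymptotically Bayes optimal for every $\Delta>0$ and all but countably many $\alpha$.
\end{example}

In the proofs, $C$ and $c$ are positive constants that may depend on $\alpha$, $K_0$, $p_*$ and $d$, unless stated otherwise. We use the standard bound $\Pp(\|\bar G\|_{op}>1+\sqrt\alpha+t)\le e^{-Nt^2/2}$ without comment. All arguments remain valid along subsequences of $N$.

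\section{Concentration}\label{sec:conc}

We first reveal a little information about $x^*$ in order to make the overlaps concentrate. For $t\ge0$ let
\[
Y=\big(\lfloor\|x^*\|^2\rfloor,\ \sqrt t\,x^*+\xi\big),\qquad \F=(\D,Y),\qquad \bar x=\E[x^*\mid\F],\qquad\Sigma=\Cov(x^*\mid\F).
\]
Replicas $x^1,x^2,\dots$ are independent samples from the law of $x^*$ given $\F$, and $\la\cdot\ra$ is the average over them.

\begin{lemma}\label{lem:pin}
There is $t=t_N\le N^{-1/2}$ such that $I(x^*;Y)\le C\sqrt N$, $\E\|\Sigma\|_F^2\le CN^{3/2}$ and
\[
\E\big\la\big|(x^l-\bar x)\cdot(x^{l'}-\bar x)-\mathbf 1_{l=l'}\tr\Sigma\big|\big\ra\le CN^{7/8}\quad\text{for all }l,l'.
\]
\end{lemma}

\begin{proof}
For a Gaussian channel, $\frac d{dt}\E\tr\Sigma=-\E\|\Sigma\|_F^2$; see \cite{EM}. Since $0\le\E\tr\Sigma\le CN$, some $t\le N^{-1/2}$ satisfies the bound on $\Sigma$. The first component of $Y$ has entropy at most $C\ln N$, so $I(x^*;Y)\le C\ln N+t\,\E\|x^*\|^2/2\le C\sqrt N$.

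For $l\ne l'$ the last expectation is at most $\E\|\Sigma\|_F\le CN^{3/4}$. For $l=l'$, note that $Y$ determines $\|x^l\|^2$ up to $1$. Hence $|\|x^l-\bar x\|^2-\tr\Sigma|\le1+2|\bar x\cdot(x^l-\bar x)|$. The mean of the right side is at most $1+2\E\|\bar x\|\,\|\Sigma\|_F^{1/2}\le CN^{7/8}$.
\end{proof}

We fix this $t$ from now on. At a regular $\alpha$ the extra information is irrelevant.

\begin{lemma}\label{lem:reg}
If $\alpha$ is regular, then $\E\|\bar x-\hat x\|^2=o(N)$ and $\E\|\Cov(x^*\mid\D)\|_{op}=o(N)$. Moreover, $\Err$ differs by $o(1)$ in $L^1$ from each of
\[
\frac{\tr\Sigma}N,\qquad\frac{\|x^*\|^2-\|\hat x\|^2}N,\qquad\E[\Err\mid\D].
\]
\end{lemma}

\begin{proof}
Extend the sample to an infinite sequence $(g_k,y_k)$, and let $\D_j$ consist of its first $j$ terms. Put $\hat x_j=\E[x^*\mid\D_j]$ and $\bar x_j=\E[x^*\mid\D_j,Y]$. Fix $\beta>0$ and let $M_+=\lfloor(\alpha+\beta)N\rfloor$. We have $I(Y;\D_{M_+})\le I(Y;x^*)\le C\sqrt N$. By the chain rule, some $j\in[M,M_+)$ satisfies
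\[
I_j:=I(Y;g_{j+1},y_{j+1}\mid\D_j)=o(1).
\]
Consider the variable $y_{j+1}\operatorname{sign}(g_{j+1}\cdot(\bar x_j-\hat x_j))$. Compare its mean under the true law with its mean under the law that has the same conditional marginals but makes $Y$ and $(g_{j+1},y_{j+1})$ independent given $\D_j$. The difference is $\sqrt{2/(\pi N)}\,\E\|\bar x_j-\hat x_j\|$. The variable has bounded second moment under both laws, and their squared Hellinger distance is at most $I_j$. By Cauchy--Schwarz the difference is at most $C\sqrt{I_j}$. With \eqref{moment} this gives $\E\|\bar x_j-\hat x_j\|^2=o(N)$. Therefore
\[
\E\|x^*-\bar x\|^2\ge\E\|x^*-\bar x_j\|^2=\E\|x^*-\hat x_j\|^2-o(N)\ge N\mmse_N(\alpha+\beta)-o(N).
\]
Since $\E\|\bar x-\hat x\|^2=N\mmse_N(\alpha)-\E\|x^*-\bar x\|^2$, the first claim follows from \eqref{regular}. The second follows from $\Cov(x^*\mid\D)=\E[\Sigma\mid\D]+\Cov(\bar x\mid\D)$.

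The first claim and Lemma~\ref{lem:pin} give the comparison of $\Err$ with $\tr\Sigma/N$. The second claim gives $\E|\hat x\cdot(x^*-\hat x)|=o(N)$, which is the second comparison. Finally, $\|x^*\|^2/N-(\|y\|^2/M-\E z_1^2)\to0$ in $L^1$. So $\Err$ is within $o(1)$ in $L^1$ of a function of $\D$, and hence of $\E[\Err\mid\D]$.
\end{proof}

\section{The upper bound}\label{sec:upper}

\subsection{The loss function}

Let $p=e^u$ be $d$-smooth and let $v>0$.

\begin{lemma}\label{lem:loss}
The function $\ell_v$ is smooth and bounded below, and
\[
-1/v\le\ell_v''\le d,\qquad\ell_v'(s)^2\le C(1+s^2+v),\qquad0<J_v\le\min(d,1/v).
\]
Moreover,
\begin{align}
\E\big[p(s+\sqrt v\,\xi)\,e^{\ell_v'(s)\sqrt v\,\xi}\big]&=e^{-\ell_v(s)},\label{tilt}\\
\sup_s\Big\{-\ell_v(s)-\frac{(w-s)^2}{2v}\Big\}&=\ln p_v(w),\label{moreau}
\end{align}
and the supremum is attained at $s=w+v(\ln p_v)'(w)$.
\end{lemma}

\begin{proof}
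Integrating $p(s+t)\ge p(s)e^{u'(s)t-dt^2/2}$ over $t$ shows that $p\le\sqrt{d/(2\pi)}$. The function $\Lambda(\mu)=\ln p_v(v\mu)+v\mu^2/2$ is, up to a constant, the log-Laplace transform of $p(x)e^{-x^2/(2v)}$. So $\Lambda''(\mu)$ is the variance of a tilted density, and the Cram\'er--Rao inequality gives $\Lambda''\ge(d+1/v)^{-1}$. By \eqref{loss}, $\ell_v(s)=\Lambda^*(s)-s^2/(2v)$, where $\Lambda^*$ is the Legendre transform. This gives smoothness and the bounds on $\ell_v''$. Legendre duality gives \eqref{moreau} and its maximizer.

Setting $w=s+v\lambda$ in \eqref{loss}, we find
\[
\ell_v(s)=\sup_\lambda\big\{-\ln\E[p(s+\sqrt v\,\xi)e^{\lambda\sqrt v\,\xi}]\big\},
\]
with maximizer $\lambda=\ell_v'(s)$. This is \eqref{tilt}. Taking $\lambda=0$ gives $\ell_v\ge-C$, and Jensen's inequality gives $\ell_v(s)\le-u(s)+dv/2$. Since $\ell_v''\le d$, we have $(\ell_v')^2\le2d(\ell_v-\inf\ell_v)$, and the bound on $\ell_v'$ follows.

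Finally, let $z\sim p$ and $w=z+\sqrt v\,\xi$. Then $\E[z\mid w]-w=v(\ln p_v)'(w)$, so
\[
v=v^2J_v+\E\operatorname{Var}(z\mid w)\ge v^2J_v+(d+1/v)^{-1}.
\]
That is, $J_v\le d/(1+dv)$.
\end{proof}

In the rest of this section the constants do not depend on the postulated triple $(P,p,v)$, nor on the smoothness constant of $p$. For $\chi>0$ put
\[
t_\chi=\frac{J_v(\chi-v)}2,\qquad\psi_\chi(w)=e^{-t_\chi}\sup_s\exp\Big(-\ell_v(s)-\frac{(w-s)^2}{2\chi}\Big).
\]
Here $\chi$ is a parameter rather than a smoothing, and we write $\psi_{\chi,b}=\psi_\chi*\mathcal N(0,b)$. Note that $t_\chi>-1/2$ and that $\psi_v=p_v$. The following lemma is the key property of the loss.

\begin{lemma}\label{lem:1d}
For every $\chi>0$ we have $\int\psi_\chi\le(1+t_\chi)e^{-t_\chi}\le1$.
\end{lemma}

\begin{proof}
Let $F_w(s)=\exp(-\ell_v(s)-(w-s)^2/(2\chi))$. It vanishes at infinity, so $\sup F_w\le\frac12\int|F_w'(s)|\,ds$, with equality when $F_w$ is unimodal. Integrating over $w$,
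\[
e^{t_\chi}\int\psi_\chi\le\Theta(\chi):=\sqrt{\frac\pi2}\int e^{-\ell_v(s)}\,\E\big|\xi-\sqrt\chi\,\ell_v'(s)\big|\,ds .
\]
For $\chi=v$ every $F_w$ is log-concave, and therefore $\Theta(v)=\int p_v=1$. The derivative of $t\mapsto\E|\xi-\sqrt t|$ is $\Pp(|\xi|\le\sqrt t)/(2\sqrt t)$, which is decreasing. Thus $\Theta$ is concave, and in particular finite.

Evaluating $F_w$ at $s=w+v(\ln p_v)'(w)$ and using $e^x\ge1+x$ gives
\[
\Theta(\chi)\ge1+\frac{v^2J_v}2\Big(\frac1v-\frac1\chi\Big).
\]
So the concave function $\Theta$ is touched from below at $v$ by a smooth function of slope $J_v/2$. Hence $\Theta(\chi)\le1+J_v(\chi-v)/2=1+t_\chi$ for all $\chi$.
\end{proof}

\begin{lemma}\label{lem:env}
For $n\ge1$ let $\chi_j=j/(nJ_v)$, $j\ge1$. There is a $\sqrt{nJ_v}$-Lipschitz function $f_n$ on $\R^n$ such that
\[
\sum_{k\le n}\Big(\frac{J_vv}2-\ell_v(w_k)\Big)\le f_n(w),\qquad e^{f_n(w)}\le2\sum_{j\ge1}\prod_{k\le n}\psi_{\chi_j}(w_k).
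\]
Moreover $\sum_j\int\psi_{\chi_j}\le Cn$, and hence $\int e^{f_n}\le Cn$.
\end{lemma}

\begin{proof}
With $\tau=\sqrt{nJ_v}$, take
\[
f_n(w)=\frac{\tau^2v}2+\sup_{s\in\R^n}\Big\{-\sum_k\ell_v(s_k)-\tau\|w-s\|\Big\}.
\]
It is $\tau$-Lipschitz and satisfies the first inequality. Given $D=\|w-s\|$, choose $j\ge1$ with $|\tau D-j|\le1$. Then
\[
\frac{D^2}{2\chi_j}+\frac{\tau^2\chi_j}2-\tau D=\frac{(\tau D-j)^2}{2j}\le\frac12,
\]
which gives the second inequality. The last claim follows from Lemma~\ref{lem:1d}, because $|t_{\chi_j}-j/(2n)|\le1/2$.
\end{proof}

This completes the proof of \eqref{kraft}.

\subsection{A Hellinger affinity}

For $a\in\R$ and $b,b_*\ge0$ define
\[
\A(a,b,b_*)=\sup_{\chi>0}\A_\chi,\qquad\A_\chi=\E\int\sqrt{\psi_{\chi,b}(w-a\xi)\,p_{*,b_*}(w)}\,dw .
\]
By Cauchy--Schwarz, $\A_\chi^2\le\int\psi_\chi\le1$.

\begin{lemma}\label{lem:aff}
If $b_*\le K$, then with constants depending only on $K$ and $p_*$,
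\begin{gather}
1+a^2+b\le C\A^{-4},\qquad1-\A\ge c\min(1,a^2),\label{aff1}\\
1-\A\ge c\min\big(1,(v+b-b_*)^2\big)-\|p-p_*\|_1^2.\label{aff2}
\end{gather}
\end{lemma}

\begin{proof}
By Jensen's inequality, $\A_\chi\le\|\psi_{\chi,a^2+b}\|_\infty^{1/2}\int\sqrt{p_{*,b_*}}\le C(a^2+b)^{-1/4}$, since $p_*$ has finite variance. This proves the first bound.

Fix $\chi$ and write $\A_\chi=1-\eps^2$. For the other two bounds we may assume that $\eps$ and, in \eqref{aff2}, $\|p-p_*\|_1$ are smaller than any chosen constant. Cauchy--Schwarz gives $\E\|\psi_{\chi,b}(\cdot-a\xi)-p_{*,b_*}\|_1\le3\eps$. Fix $k>0$ at which the Fourier transform satisfies $|\widehat{p_*}(k)|\ge1/2$. Then
\[
\E\big|Ae^{ika\xi}-B\big|\le3\eps,\qquad A=\widehat{\psi_\chi}(k)e^{-bk^2/2},\quad B=\widehat{p_*}(k)e^{-b_*k^2/2},\quad|B|\ge c .
\]
Hence $\big||A|-|B|\big|\le3\eps$ and $|A|\,\E|e^{ika\xi}-e^{ika\xi'}|\le6\eps$, where $\xi'$ is an independent copy of $\xi$. This yields $\min(1,|a|)\le C\eps$ and proves \eqref{aff1}.

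Next, $1-2\eps^2\le\int\psi_\chi\le(1+t_\chi)e^{-t_\chi}$ forces $|t_\chi|\le C\eps$. The function $e^{t_\chi}\psi_\chi$ is pointwise monotone in $\chi$ and equals $p_v$ at $\chi=v$. Therefore
\[
\|e^{t_\chi}\psi_\chi-p_v\|_1=\Big|e^{t_\chi}\int\psi_\chi-1\Big|\le C\eps .
\]
So $\widehat{\psi_\chi}(k)$ is within $C\eps+\|p-p_*\|_1$ of $\widehat{p_*}(k)e^{-vk^2/2}$. Comparing $|A|$ with $|B|$ gives
\[
\big|e^{-(v+b)k^2/2}-e^{-b_*k^2/2}\big|\le C(\eps+\|p-p_*\|_1),
\]
and \eqref{aff2} follows.
\end{proof}

\subsection{Leaving out a block of samples}

Let $40\le n<M$. Split the data into the first $M-n$ samples $\D'=(G',y')$ and the last $n$ samples $(G'',y'')$. Let $\be$ be a unit vector depending only on $\D'$. For $m\in\R^N$ put
\[
m^\perp=m-(\be\cdot m)\be,\qquad\theta(m)=\frac{\be\cdot m}{\sqrt N},\qquad b(m)=\frac{\|m^\perp\|^2}N,
\]
and write $\theta_*=\theta(x^*)$ and $b_*=b(x^*)$.

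\begin{proposition}\label{prop:upper}
Let $n=n_N\to\infty$, fix $K$, and take a deterministic list of at most $N^3$ triples $(P,p,v)$ with $v\ge1/N$. Outside an event of probability $o(1)$, if $\|x^*\|^2\le KN$, then for every triple in the list and every $m\in\R^N$,
\begin{align}
H(m)&\le\ln Z_*-cn\min\big(1,(\theta(m)-\theta_*)^2\big)+C\ln N,\label{up1}\\
H(m)&\le\ln Z_*-cn\min\big(1,(v+b(m)-b_*)^2\big)+n\|p-p_*\|_1^2+C\ln N.\label{up2}
\end{align}
The constants depend only on $\alpha$, $K$ and $p_*$.
\end{proposition}

\begin{proof}
Fix a triple. Put $\tau^2=nJ_v$ and $F(m)=-R_\gamma(m)+f_{M-n}(y'-\bar G'm)$. Then $H(m)\le F(m)+f_n(y''-\bar G''m)$. Lemmas~\ref{lem:int} and~\ref{lem:env} and \eqref{willsprior} give
\begin{equation}\label{first}
\E_{G'}\int W_{\tau^2/N}(F)\,dy'\le CN .
\end{equation}
Let $\delta=N^{-2}$. Since $J_v\le N$, we have $\tau\delta\sqrt n\le C$. For $\iota=(\theta,b)\in\delta\mathbb Z\times\delta^2\mathbb N$ define a cell and a weight by
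\[
S_\iota=\{m:|\theta(m)-\theta|\le\delta,\ b-\delta^2\le b(m)\le b\},\qquad w_\iota=\frac{c\,\delta^3}{(1+\theta^2)(1+b^2)},
\]
with $c$ such that $\sum_\iota w_\iota\le1$. Let $\omega=G''\be$. It is a standard Gaussian vector independent of $(x^*,\D')$, so the event $\Omega=\{\|\omega\|\le2\sqrt n\}$ has probability $1-o(1)$.

\smallskip\noindent\emph{Step 1: one cell.}
Hold $\D'$, $y''$ and $\omega$ fixed, with $\|\omega\|\le2\sqrt n$. Let $\E_\perp$ denote Gaussian integration over the restriction of $G''$ to $\be^\perp$. We claim that
\begin{equation}\label{cell}
\E_\perp\exp\sup_{S_\iota}H\le C\,W_{\tau^2/N}(F)\,\Psi_\iota,\qquad\Psi_\iota=\sum_{j\ge1}\prod_{k\le n}\psi_{\chi_j,b}(y''_k-\theta\omega_k).
\end{equation}
For $m\in S_\iota$ put $\check m=m^\perp/\sqrt N+(b-b(m))^{1/2}\be$, so that $\|\check m\|^2=b$. Let $\check G=G''+(\xi'-\omega)\be^\top$ with a new standard Gaussian vector $\xi'$. This is a standard Gaussian matrix. On the event $\|\xi'\|\le2\sqrt n$, which has probability at least $3/4$,
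\[
f_n(y''-\bar G''m)\le f_n(y''-\theta\omega-\check G\check m)+4\tau\delta\sqrt n\qquad\text{for all }m\in S_\iota .
\]
Apply Lemma~\ref{lem:comp} to the family $(F(m),\check m)$. The first factor in its bound is at most $2\Psi_\iota$, by Lemma~\ref{lem:env}. In the second factor replace $\check m$ by $m/\sqrt N-\theta\be$. These two vectors have the same projection on $\be^\perp$, and both have a component of size at most $\delta$ along $\be$. Integrating over $g\cdot\be$ separately, we see that the replacement costs a bounded factor. By translation invariance, the resulting expression is at most $W_{\tau^2/N}(F)$. This proves \eqref{cell}.

\smallskip\noindent\emph{Step 2: change of measure.}
Let
\[
Q_\iota=\prod_{k\le n}p_{*,b}(y''_k-\theta\omega_k),\qquad Q=\sum_\iota w_\iota Q_\iota,\qquad Q_*=\prod_{k\le n}p_{*,b_*}(y''_k-\theta_*\omega_k).
\]
Then $Q$ is a function of the data with $\int Q\,dy''\le1$. Use \eqref{change}, then \eqref{cell}, integrate over $y''$, and finally use \eqref{first}. This gives
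\begin{equation}\label{markov1}
\E\Big[\mathbf 1_\Omega\sum_\iota w_\iota\,\frac{\exp\sup_{S_\iota}H}{Z_*}\,\frac Q{\Psi_\iota}\Big]\le CN .
\end{equation}

\smallskip\noindent\emph{Step 3: the true law of the block.}
Given $(x^*,\D',\omega)$, the density of $y''$ is $Q_*$. Let $\A_\iota=\A(\theta-\theta_*,b,b_*)$. The square root is subadditive and the pairs $(\omega_k,y_k'')$ are conditionally independent, so
\[
\E\big[\sqrt{\Psi_\iota/Q_*}\mid x^*,\D'\big]\le\sum_j\A_{\chi_j}^n\le\A_\iota^{n-2}\sum_j\int\psi_{\chi_j}\le Cn\,\A_\iota^{n-2}.
\]
Hence
\begin{equation}\label{markov2}
\E\sum_\iota w_\iota\,\A_\iota^{2-n}\sqrt{\Psi_\iota/Q_*}\le CN .
\end{equation}

We also need to compare $Q$ with $Q_*$. Smoothness of $p_*$ gives
\[
\KL(p_*\|p_*(\cdot-a))+\KL(p_*\|p_*(\cdot+a))\le Ca^2,
\]
so $\|p_*-p_*(\cdot-a)\|_1\le C|a|$ by Pinsker's inequality. For a cell $S_\iota$ containing $x^*$, it follows that $\E_\omega\|Q_\iota-Q_*\|_1\le Cn\delta$. Thus $Q_\iota\ge Q_*/2$ with probability $1-o(1)$. On that event, $\|x^*\|^2\le KN$ implies $Q\ge N^{-C}Q_*$. This event and $\Omega$ do not depend on the triple.

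\smallskip\noindent\emph{Step 4: conclusion.}
By Markov's inequality and a union bound, with probability $1-O(1/N)$ the random variables in \eqref{markov1} and \eqref{markov2} are at most $N^5$ for all triples in the list. On the intersection of these events, for all $\iota$,
\[
\sup_{S_\iota}H\le\ln Z_*-2(n-2)\ln(1/\A_\iota)+3\ln(1/w_\iota)+C\ln N .
\]
The first bound in \eqref{aff1} gives $\ln(1/w_\iota)\le C\ln N+12\ln(1/\A_\iota)$. Since $n\ge40$, we obtain
\[
\sup_{S_\iota}H\le\ln Z_*-n(1-\A_\iota)+C\ln N .
\]
Now apply Lemma~\ref{lem:aff}. Replacing $(\theta,b)$ by $(\theta(m),b(m))$ costs $O(n\delta)$.
\end{proof}

\section{The lower bound}\label{sec:lower}

We now exhibit a point near $\hat x$ at which $H$ is almost $\ln Z_*$. This point may depend on auxiliary randomness.

\begin{proposition}\label{prop:lower}
Let $\alpha$ be regular, let $p$ be $d$-smooth, and let $v$ be a tuning with $\eps_N\le1$. There is a random vector $m_0$ such that
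\[
\E\|m_0-\hat x\|^2\le CN\eps_N+o(N),\qquad\E\big|H(m_0)-\ln Z_*\big|\le CN\sqrt{\eps_N}+o(N).
\]
\end{proposition}

\begin{proof}
We use the notation of Section~\ref{sec:conc}, write $u=\ln p$, and let $\varrho_N$ stand for any quantity of the form $CN\sqrt{\eps_N}+o(N)$.

Let $\bar\zeta=y-\bar G\bar x$. Let $x^\circ$ and $\zeta^\circ$ be obtained from $\bar x$ and $\bar\zeta$ by rounding each coordinate down to $N^{-1}\mathbb Z$. The variable
\[
U=\big(x^\circ,\zeta^\circ,v,\lceil\|\bar G\|_{op}\rceil\big)
\]
is a discrete function of $\F$. Each of its $O(N)$ coordinates has Shannon entropy $O(\ln N)$, so $\Ent(U)\le CN\ln N$. We have $\E\ln Z_*=-Mh(z_1)-I(x^*;\D)$. By Lemma~\ref{lem:pin},
\[
I(x^*;U)+I(x^*;\F\mid U)=I(x^*;\F)\le I(x^*;\D)+C\sqrt N .
\]
Since $\E u(z_1)=-h(z_1)-\KL(p_*\|p)$, it follows that
\begin{equation}\label{split}
\E\ln Z_*\le M\,\E u(z_1)-I(x^*;U)-I(x^*;\F\mid U)+\varrho_N .
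\end{equation}
The first information term will control the penalty, and the second will control the loss.

\smallskip\noindent\emph{Step 1: the penalty.}
Choose $x'$, with law $P'$, such that $\E\|x'-x^*\|^2+\KL(P'\|P)\le N\eps_N+1$. Take it conditionally independent of everything else given $x^*$. Put $m_0=\E[x'\mid U]$. The vector $\E[x^*\mid U]=\E[\bar x\mid U]$ lies in the same rounding cube as $\bar x$. Hence
\[
\|m_0-\bar x\|\le\|\E[x'-x^*\mid U]\|+N^{-1/2}.
\]
The variable $\lceil\|\bar G\|_{op}\rceil$ is a function of $U$ and is independent of $(x^*,x')$. Therefore
\begin{equation}\label{m0}
\E\|m_0-\bar x\|^2+\E\|y-\bar Gm_0-\zeta^\circ\|^2\le CN\eps_N+o(N).
\end{equation}
With Lemma~\ref{lem:reg}, this proves the first assertion.

For any probability measure $\nu$ with mean $m$, the Gibbs variational principle applied in \eqref{penalty} gives
\[
R_\gamma(m)\le\KL(\nu\|P)+\frac\gamma2\int\|x-m\|^2\nu(dx).
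\]
Take for $\nu$ the law of $x'$ given $U$. Then
\[
\E\KL(\nu\|P)=I(x';U)+\KL(P'\|P)\le I(x^*;U)+N\eps_N+1 .
\]
The total variance of $\nu$ is at most $\E[\|x'-x^\circ\|^2\mid U]$, and $\gamma\le\alpha d$ is a function of $U$. So
\[
\E\,\gamma\Big(\int\|x-m_0\|^2\nu(dx)-Nv\Big)\le\E\,\gamma\big(\|x^*-\bar x\|^2-Nv\big)+\varrho_N\le\varrho_N,
\]
where the last step uses Lemma~\ref{lem:reg} and $\E|v-\Err|\le\eps_N$. We have shown that
\begin{equation}\label{lowpen}
\E\big[R_\gamma(m_0)-MJ_vv/2\big]\le I(x^*;U)+\varrho_N .
\end{equation}

\smallskip\noindent\emph{Step 2: a test function of many replicas.}
Let $L=\lceil\ln^2N\rceil$. Given a value of $U$ and points $x^1,\dots,x^L\in\R^N$, let $A$ be the $N\times L$ matrix with columns $A_l=(x^l-x^\circ)/\sqrt N$. Write $A=O(A^\top A)^{1/2}$, where $O$ has orthonormal columns $O_l$ and is chosen measurably. Put $s^l=-\sqrt v\,GO_l$, $\lambda_k=\ell_v'(\zeta^\circ_k)$ and
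\[
T=\sum_{l\le L}\sum_{k\le M}\big(u(\zeta^\circ_k+s^l_k)+\lambda_ks^l_k+\ell_v(\zeta^\circ_k)\big).
\]
If the value of $U$ and the points are held fixed and $G$ is standard Gaussian, the $s_k^l$ are i.i.d.\ $\mathcal N(0,v)$. By \eqref{tilt}, $\E_Ge^T=1$.

For each possible value $\mathsf u$ of $U$, let $\nu_{\mathsf u}$ be the law of $x^*$ given $U=\mathsf u$, and let $B_{\mathsf u}(G)=\int e^Td\nu_{\mathsf u}^{\otimes L}$. Then $\sum_{\mathsf u}\Pp(U=\mathsf u)B_{\mathsf u}(G)$ has mean one. Keeping only the term $\mathsf u=U$ and using Jensen's inequality, we get $\E\ln B_U(G)\le\Ent(U)$. Now let $\mu$ be the law of $x^*$ given $\F$. The Gibbs variational principle gives
\begin{equation}\label{dv}
L\,I(x^*;\F\mid U)=\E\KL\big(\mu^{\otimes L}\|\nu_U^{\otimes L}\big)\ge\E\la T\ra-\Ent(U).
\end{equation}
Note that $\Ent(U)/L=o(N)$.

\smallskip\noindent\emph{Step 3: the loss.}
Let the $x^l$ now be replicas and put $\zeta^l=y-\bar Gx^l$. Under $\E\la\cdot\ra$ the vector $\zeta^l$ has the law of $z$, and $\la\zeta^l\ra=\bar\zeta$. Define
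\[
r^l=\zeta^\circ+s^l-\zeta^l=(\zeta^\circ-\bar\zeta)+\bar G(x^\circ-\bar x)+G(A_l-\sqrt v\,O_l).
\]
If $\sigma_1,\dots,\sigma_L$ are the singular values of $A$, then
\[
\|A-\sqrt v\,O\|_F^2=\sum_l(\sigma_l-\sqrt v)^2\le\sum_l|\sigma_l^2-v|\le\sum_{l,l'}\big|A_l\cdot A_{l'}-v\mathbf 1_{l=l'}\big| .
\]
By Lemmas~\ref{lem:pin} and~\ref{lem:reg}, the mean of the right side is at most $L(\eps_N+o(1))+CL^2N^{-1/8}$. The event $\|\bar G\|_{op}>2+\sqrt\alpha$ contributes an exponentially small amount, by \eqref{moment} and Cauchy--Schwarz. Therefore
\[
\frac1L\sum_{l\le L}\E\la\|r^l\|^2\ra\le CN\eps_N+o(N).
\]
We use the following three facts:
\begin{gather*}
u(\zeta+r)\ge u(\zeta)-d(1+|\zeta|)|r|-dr^2/2,\\
\la\lambda\cdot s^l\ra=\lambda\cdot(\bar\zeta-\zeta^\circ+\la r^l\ra),\qquad\E\|\lambda\|^2\le CN .
\end{gather*}
The last one follows from Lemma~\ref{lem:loss}. With Cauchy--Schwarz they give
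\[
\frac1L\E\la T\ra\ge M\,\E u(z_1)+\E\sum_{k\le M}\ell_v(\zeta_k^\circ)-\varrho_N .
\]
Since $\ell_v''\le d$, \eqref{m0} allows us to replace $\zeta^\circ$ by $y-\bar Gm_0$ at the cost of another $\varrho_N$. By \eqref{dv},
\begin{equation}\label{lowloss}
\E\sum_{k\le M}\ell_v\big(y_k-(\bar Gm_0)_k\big)\le I(x^*;\F\mid U)-M\,\E u(z_1)+\varrho_N .
\end{equation}

Together, \eqref{split}, \eqref{lowpen} and \eqref{lowloss} give $\E[\ln Z_*-H(m_0)]\le\varrho_N$. On the other hand, summing \eqref{kraft} over the possible values of $v$ shows that $\E(H(m_0)-\ln Z_*)_+\le C\ln N$. The second assertion follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proofmain}

For $0<\beta<\alpha$ choose $n$ so that $M-n=\lfloor(\alpha-\beta)N\rfloor$. Let $\hat x'=\E[x^*\mid\D']$, and let $\be$ be the direction of $\hat x'$, or a fixed unit vector if $\hat x'=0$. Then
\[
\frac1N\E\|\hat x-\hat x'\|^2=\mmse_N(\alpha-\beta)-\mmse_N(\alpha).
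\]

For each $\eps\in(0,1)$ take any sequence of postulated models with $\limsup_N\eps_N\le\eps$. We write $o_*(1)$ for a random variable that tends to zero in probability when first $N\to\infty$, then $\eps\to0$, and then $\beta\to0$. By \eqref{regular}, $\|\hat x-\hat x'\|^2/N=o_*(1)$. Since $\hat x'$ is parallel to $\be$, this gives the first two of the relations
\begin{equation}\label{geometry}
b(\hat x)=o_*(1),\qquad b_*\le\Err+o_*(1),\qquad\theta_*=\theta(\hat x)+o_*(1).
\end{equation}
The third follows from the covariance bound in Lemma~\ref{lem:reg}.

Let $m$ satisfy $\C(m)\le\min\C+\eps N$. By Proposition~\ref{prop:lower},
\[
\frac{\ln Z_*-H(m)}n\le\frac{|\ln Z_*-H(m_0)|+\eps N}n=o_*(1).
\]
Also $\|p-p_*\|_1^2\le2\eps_N$ by Pinsker's inequality. Apply Proposition~\ref{prop:upper} to the list of all possible values of $v$. The event $\|x^*\|^2>KN$ has arbitrarily small probability for large $K$, so we obtain
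\[
\theta(m)=\theta_*+o_*(1),\qquad v+b(m)=b_*+o_*(1),
\]
uniformly over all such $m$. Since $v=\Err+o_*(1)$, \eqref{geometry} gives $b(m)=o_*(1)$ and $\theta(m)=\theta(\hat x)+o_*(1)$. Hence
\begin{equation}\label{distance}
\frac{\|m-\hat x\|}{\sqrt N}\le|\theta(m)-\theta(\hat x)|+\sqrt{b(m)}+\sqrt{b(\hat x)}=o_*(1).
\end{equation}
The left side does not depend on $\beta$, and the postulated models were arbitrary. This proves the theorem.\qed

\section{Proofs of Theorems \ref{thm:iid} and \ref{thm:univ} and of Proposition \ref{prop:bcps}}\label{sec:others}

\subsection{Proof of Theorem \ref{thm:iid}}

We use the following result of Barbier, Krzakala, Macris, Miolane and Zdeborov\'a \cite[Theorems 1 and 2, Proposition 1]{BKMMZ}, specialized to additive noise. Under the hypotheses of Theorem~\ref{thm:iid} there is a set $D^*\subset(0,\infty)$ with countable complement, on which \eqref{potential} has a unique minimizer $v_*(\alpha)$ that is continuous in $\alpha$. For $\alpha\in D^*$, a sample $x$ from the law of $x^*$ given $\D$ satisfies $|x\cdot x^*|/N\to\E X^2-v_*$ in probability.

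The minimizer is positive. Indeed, the first term of \eqref{potential} has slope $\alpha J_v/2\le\alpha d/2$. The second term is infinite or has slope $-\infty$ at $v=0$, because $I(X;\sqrt rX+\xi)$ is strictly increasing in $r$.

Suppose that $\alpha\in D^*$ is regular. The covariance bound in Lemma~\ref{lem:reg} gives $(x\cdot x^*-\|\hat x\|^2)/N\to0$ in probability. Thus $\|\hat x\|^2/N\to\E X^2-v_*$, and the same lemma gives $\Err\to v_*$ in $L^1$.

It remains to check that every $\alpha\in D^*$ is regular. By Helly's theorem, any subsequence has a further subsequence along which $\mmse_N$ converges pointwise. Along it all but countably many $\alpha$ are regular, so the limit equals $v_*$ outside a countable set. By monotonicity and the continuity of $v_*$ on $D^*$, we conclude that $\mmse_N\to v_*$ on all of $D^*$ and that \eqref{regular} holds there.

So for $\alpha\in D^*$ the constant tuning $v_*$ satisfies $\eps_N\to0$, and Theorem~\ref{thm:main} applies.\qed

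\subsection{Proof of Theorem \ref{thm:univ}}

We first show that the list contains models with arbitrarily small mismatch. Quantize each $x_i^*$ to $x_i'$, using a fixed finite set of rational numbers and with mean square error at most $\eps$. The sequence $(x_i')$ is stationary, so $\Ent(x_1',\dots,x_k')/k$ converges to its entropy rate $\bar h$. Choose $k$ such that this ratio is at most $\bar h+\eps$. Choose a rational block law with respect to which the law of $(x_1',\dots,x_k')$ has relative entropy at most $\eps$. Let $P$ be the corresponding block prior and let $P'$ be the law of $(x_i')_{i\le N}$. By stationarity,
\[
\limsup_{N\to\infty}\frac1N\KL(P'\|P)\le(\bar h+2\eps)-\bar h=2\eps .
\]
Next, take an integer $d$ such that $p_*$ is $d$-smooth. If $d$-smooth densities satisfy $\ln p\to\ln p_*$ locally uniformly, then $\KL(p_*\|p)\to0$ by dominated convergence.

A diagonal argument now gives $j_N\le N$ such that $p^{j_N}$ is $d$-smooth and $\mathsf d_N\to0$. Let $v$ be the rounded posterior variance, so that $\eps_N\to0$. Proposition~\ref{prop:lower} provides $m_0$ with
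\[
\C_{j_N,v}(m_0)+\eta\|m_0\|^2=-\ln Z_*+\eta\|\hat x\|^2+o_{\Pp}(N).
\]

Choose $n$ and $\be$ as in Section~\ref{sec:proofmain}. Let $o_*(1)$ now refer to the limits $N\to\infty$, $\eta\to0$, $\beta\to0$, in this order. Put $m=\tilde x_\eta$. Inequality \eqref{up1} holds simultaneously for all $N^3$ triples under consideration. So with probability $1-o(1)$, on $\|x^*\|^2\le KN$, the minimality of $m$ gives
\[
cn\min\big(1,(\theta(m)-\theta_*)^2\big)+\eta\|m\|^2\le\eta\|\hat x\|^2+o_{\Pp}(N).
\]
The first term on the left and \eqref{geometry} show that $\theta(m)=\theta(\hat x)+o_*(1)$. The second term shows that
\[
\theta(m)^2+b(m)\le\theta(\hat x)^2+b(\hat x)+o_*(1).
\]
Hence $b(m)=o_*(1)$, and \eqref{distance} finishes the proof.\qed

\subsection{Proof of Proposition \ref{prop:bcps}}

In this proof $\la\cdot\ra$ is the average over a sample $x$ from the mismatched posterior, and $\zeta=y-\bar Gx$. Since $p_v$ is log-concave, the function $\Lambda$ of Lemma~\ref{lem:loss} satisfies $\Lambda''\le v$. So $\ell_v$ is convex and $\C$ is $2\kappa$-strongly convex. Integration by parts in $x$ gives $2\kappa\la x\ra=-\bar G^\top\la u'(\zeta)\ra$, where scalar functions act coordinatewise. Therefore
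\[
\nabla\C(\la x\ra)=-\bar G^\top\big(\la u'(\zeta)\ra+\ell_v'(\la\zeta\ra)\big).
\]
It suffices to show that $\la u'(\zeta_1)\ra+\ell_v'(\la\zeta_1\ra)\to0$ in $L^2$.

Let $\la\cdot\ra_c$ be the posterior average with the first sample removed. Let $\phi$ range over the bounded continuous functions $p(s)$, $sp(s)$ and $p'(s)$. By \cite[Theorem 3.3 and Lemma 5.3]{BCPS}, all joint moments of the variables $\la\phi(\zeta_1)\ra_c$ converge to those of $\E_\xi\phi(w+\sqrt v\,\xi)$, where $w$ is a centered Gaussian variable. Taking ratios,
\[
\big(\la\zeta_1\ra,\la u'(\zeta_1)\ra\big)\longrightarrow\big(w+v(\ln p_v)'(w),\ (\ln p_v)'(w)\big)\quad\text{in law}.
\]
Stationarity in \eqref{moreau} says that $\ell_v'(w+v(\ln p_v)'(w))=-(\ln p_v)'(w)$. This gives convergence to zero in probability. Finally, $|s|\le C(1+|u(s)|)$ for a log-concave density, and all moments $\E\la|u(\zeta_1)|^k\ra$ are bounded by \cite[Lemma 5.1]{BCPS}. So the convergence holds in $L^2$.\qed

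\end{document}
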